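\documentclass[10pt]{article}
\usepackage[margin=1.4in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\bo}[1]{\boldsymbol{#1}}
\newcommand{\slN}{\mathfrak{sl}(N)}
\newcommand{\HFK}{\widehat{\mathrm{HFK}}}
\newcommand{\HF}{\widehat{\mathrm{HF}}}
\newcommand{\rKh}{\overline{\mathrm{Kh}}}
\newcommand{\rKR}{\overline{\mathrm{KR}}}
\newcommand{\SFH}{\mathrm{SFH}}
\newcommand{\NP}{\mathsf{NP}}

\title{The dimensions of knot Floer homology and\\ Khovanov homology are hard to approximate}
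\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Unless $\NP=\mathsf{RP}$, no randomized polynomial-time algorithm estimates the logarithm of the dimension of knot Floer homology, Khovanov homology, or $\slN$ link homology to within a constant factor, or the dimension itself to within a factor of $2^{c^{1-\epsilon}}$, where $c$ is the number of crossings. The same is true for the Heegaard Floer homology of closed $3$-manifolds. The proof encodes a circuit in a knot with many twisted bands, and measures growth under twisting by sutured Floer homology with twisted coefficients.
\end{abstract}

\section{Introduction}

Khovanov homology \cite{Kho00} and knot Floer homology \cite{OS04,Ras03} can both be computed from a diagram, the latter by \cite{MOS09}, but the chain complexes involved are at least exponentially large. It is natural to ask whether the size of the homology can at least be estimated efficiently. For the Jones polynomial, such questions are well understood: it is $\#\mathsf{P}$-hard to compute \cite{JVW90}, and its values at suitable roots of unity are $\#\mathsf{P}$-hard to approximate multiplicatively \cite{Kup15}. Schmidhuber, Reilly, Zanardi, Lloyd, and Lauda \cite{SRZ25} take up the open question of whether Khovanov homology can be approximated efficiently, classically or on a quantum computer. They give a quantum algorithm that is efficient under hypotheses on the Hodge Laplacian, and they deduce from results on the Jones polynomial that accurate additive approximations of the Betti numbers are hard. See \cite{KS26} for recent work on exact algorithms.

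These lower bounds pass through the Euler characteristic. An alternating sum cannot be recovered from rough estimates of its terms, so they do not exclude an algorithm that finds the dimension of Khovanov homology to within a factor of two. For knot Floer homology the method gives nothing, since the Alexander polynomial is computable in polynomial time. Detection of the genus does not help either, because the genus problem for knots in $S^3$ lies in $\NP\cap\mathsf{coNP}$ \cite{Lac21}. In this paper, we show that even extremely rough multiplicative estimates are hard for all of these theories.

Throughout, $h(K)$ denotes any one of the following invariants of a knot $K\subset S^3$:
\begin{enumerate}[label=(\alph*),noitemsep]
\item $\dim\HFK(K;\F)$, where $\F$ is $\Q$ or $\F_2$;
\item $\dim\rKR_N(K;\F)$, the dimension of reduced $\slN$ link homology \cite{KR08}, where $N\ge2$ and $\F$ is any field;
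\item $\dim\HF(\Sigma(K);\F_2)$, where $\Sigma(K)$ is the double branched cover.
\end{enumerate}
The case $N=2$ of (b) is the dimension of reduced Khovanov homology $\rKh(K;\F)$.

\begin{thm}\label{thm:main}
Fix $h$ and constants $R>1$ and $0<\epsilon<1$. There is a randomized polynomial-time algorithm that turns a Boolean formula into a diagram of a knot $K$ with $c$ crossings and an integer $t\ge c^{1-\epsilon}$ such that
\begin{enumerate}[noitemsep]
\item if the formula is unsatisfiable, then $h(K)\le 2^t$;
\item if the formula is satisfiable, then $h(K)\ge 2^{Rt}$ with probability at least $9/10$.
\end{enumerate}
\end{thm}

\begin{cor}\label{cor:main}
Unless $\NP=\mathsf{RP}$, no randomized polynomial-time algorithm estimates $\log h(K)$ to within a constant factor, or $h(K)$ to within a factor of $2^{c^{1-\epsilon}}$, from a diagram with $c$ crossings. The same holds for $\dim\HF(Y;\F_2)$, where $Y$ is a rational homology sphere given by a triangulation with $c$ tetrahedra. Unless $\NP\subseteq\mathsf{BQP}$, no quantum polynomial-time algorithm does so either.
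\end{cor}

\begin{rem}
Since $1\le h(K)\le 2^{O(c)}$, a factor of $2^{O(c)}$ is attained trivially, so the exponent $1-\epsilon$ is essentially the best possible. We do not know whether a factor of $2^{\delta c}$ is hard for some $\delta>0$, or whether the reduction can be made deterministic. We are not aware of an earlier result that excludes even a constant-factor approximation of any of these dimensions.
\end{rem}

\begin{rem}
The long exact sequence relating reduced and unreduced Khovanov homology gives $\frac12\dim\mathrm{Kh}\le\dim\rKh\le(c+1)\dim\mathrm{Kh}$, so the results also hold for the unreduced theory. The homologies in (a) and (b) are supported in polynomially many bigradings, so it is just as hard to estimate their individual Betti numbers to within a factor of $2^{c^{1-\epsilon}}$.
\end{rem}

Our starting point is Wang's proof that $\mathfrak{sl}(P)$ link homology detects split links \cite{Wan21}. Wang adds $n$ full twists to a band that merges two components of a link, and shows that the dimension of each of these knot homologies is unbounded in $n$ exactly when no sphere separates the two components. The growth comes from sutured Floer homology with twisted coefficients, and it is carried to the other theories by spectral sequences. We twist many bands at once. The dimension is then governed by the largest collection of bands that can be cut without splitting the link, and we arrange for this to be a hard optimization problem.

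A \emph{twisting disc} for an oriented link is an embedded disc whose interior meets the link transversely in two points of opposite sign, and whose boundary misses the link. Let $K$ be a knot with disjoint twisting discs $D_1,\ldots,D_k$. For $n\in(\Z\cup\{\infty\})^k$, let $K(n)$ be the link obtained by adding $n_i$ full twists at $D_i$ if $n_i\in\Z$, and by \emph{cutting} at $D_i$ if $n_i=\infty$. To cut is to replace the two strands by two arcs, one on each side of the disc. A link is \emph{nonsplit} if its exterior is irreducible.

Theorem~\ref{thm:main} follows from a lower bound and a construction. The lower bound is a quantitative version of \cite[Theorem 2.1]{Wan21} for several bands.

\begin{prop}\label{prop:growth}
Let $K$ be a knot with disjoint twisting discs $D_1,\ldots,D_s$ such that $K(\infty,\ldots,\infty)$ is nonsplit. Let $m_i$ and $M_i$ be positive integers, and choose the $n_i$ independently and uniformly from $\{1,\ldots,M_i\}$. Then each of the inequalities
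\[
\dim\HFK(K(n);\Q)\ge m_1\cdots m_s,\qquad \dim\HF(\Sigma(K(n));\F_2)\ge m_1\cdots m_s
\]
holds with probability at least $1-\sum_i 2m_i/M_i$.
\end{prop}

The matching upper bound uses only skein exact triangles. A nonnegative invariant $d$ of oriented links with a basepoint is \emph{skein-bounded} with constant $C\ge1$ if
\[
d(L_\pm)\le d(L_\mp)+C\,d(L_0)\qquad\text{and}\qquad d(L\sqcup U)\le C\,d(L)
\]
for every oriented skein triple and every $L$, where $U$ is the unknot. Let $\alpha(G)$ be the size of a largest independent set of vertices in a graph $G$.

\begin{prop}\label{prop:construction}
There are a constant $a$ and a polynomial-time algorithm that takes a graph $G$ with $v$ vertices and at least one edge, and produces a diagram of a knot $K$ with at most $av^6$ crossings, together with $k\le av^6$ disjoint twisting discs, each spanning two adjacent strands of the diagram. Some of the discs are called \emph{heavy}, and the following statements hold.
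\begin{enumerate}
\item There is a set $S$ of discs, at least $v^5\alpha(G)$ of them heavy, such that $K(n)$ is nonsplit whenever $\{i: n_i=\infty\}=S$.
\item If $d$ is skein-bounded with constant $C$ and the $n_i$ are positive integers, then
\[
d(K(n))\le v^{bv^6}\,d(U)\,\max_S\prod_{i\in S}n_i,
\]
where $S$ ranges over the sets that contain at most $2v^5\alpha(G)$ heavy discs, and $b$ depends only on $C$.
\end{enumerate}
\end{prop}

The knot $K$ is made of fingers whose tips are hooked around earlier fingers. Cutting a finger gains a factor equal to its number of twists, but it may free later fingers, whose twists then contribute nothing. Our AND gate is a variant of the Borromean rings, which also serve as a gadget in the hardness results of \cite{dMRST21,KT21}. We give the heavy discs many random twists and the others few, and we finish with the PCP theorem \cite{ALM98}. As in \cite{Wan21}, the spectral sequences of Dowlin \cite{Dow24} and Wedrich \cite{Wed19} transfer the lower bound from knot Floer homology to Khovanov homology and $\slN$ link homology.

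\section{Twisted coefficients and random twisting}

This section proves Proposition~\ref{prop:growth}, and nothing else from it is needed later. Sections~\ref{subsec:ineq} and~\ref{subsec:nonvanishing} extend two results of \cite{Wan21} to several twisting variables. Section~\ref{subsec:random} combines them with a counting argument in the style of the Schwartz--Zippel lemma \cite{Sch80}.

\subsection{Preliminaries}

We refer to \cite{Juh06,Juh08} for sutured Floer homology. In this section $\F$ is $\Q$ or $\F_2$, and we omit the sutures from the notation.

\begin{df}
Let $c_1,\ldots,c_j$ be oriented closed curves in a balanced sutured manifold $Y$. Choose an admissible diagram for $Y$ and closed curves $\omega_i$ on the Heegaard surface that are homologous to the $c_i$. The twisted sutured Floer complex is the free module over $\F[T_1^{\pm1},\ldots,T_j^{\pm1}]$ on the usual generators, in which a disc with domain $\mathcal D$ is counted with weight
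\begin{equation}\label{eq:weight}
\prod_i T_i^{\,\omega_i\cdot\partial_\alpha\mathcal D}.
\end{equation}
Let $r(Y;c_1,\ldots,c_j)$ be the dimension of its homology over the field $\F(T_1,\ldots,T_j)$. When $j=0$ this is $\dim\SFH(Y;\F)$.
\end{df}

\begin{rem}\label{rem:signs}
Over $\Q$ the complex depends on a system of orientations. Up to equivalence, two systems differ in each $\mathrm{Spin}^c$ structure by a homomorphism $H_2(Y)\to\{\pm1\}$; see \cite{Sar11}. Suppose that intersection with $c_1,\ldots,c_j$ is an isomorphism $H_2(Y)\to\Z^j$. Then a change of system only replaces some $T_i$ by $-T_i$, and $r$ is unaffected. This hypothesis holds in all of our applications over $\Q$.
\end{rem}

\subsection{A surgery inequality}\label{subsec:ineq}

\begin{lem}\label{lem:ineq}
Let $c\subset Y$ be a knot disjoint from $c_1,\ldots,c_j$, with meridian $\mu$ and integer framing $\lambda$. For $p\ge1$, the surgeries $Y_\lambda$ and $Y_{\lambda+p\mu}$ on $c$ satisfy
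\[
r(Y_\lambda;c_1,\ldots,c_j)+r(Y_{\lambda+p\mu};c_1,\ldots,c_j)\ \ge\ p\cdot r(Y;c_1,\ldots,c_j,c).
\]
\end{lem}

\begin{proof}
By \cite[Proposition 2.11]{Wan21}, the sutured version of \cite[Theorem 3.1]{OS08}, there is an exact triangle
\[
\SFH(Y_\lambda;\F)\to\SFH(Y_{\lambda+p\mu};\F)\to\SFH\bigl(Y;\F[T]/(T^p-1)\bigr)\to\cdots
\]
in which the variable $T$ twists along $c$. We first check that it persists when all three terms are also twisted along $c_1,\ldots,c_j$, with $\F$ replaced by $\Lambda=\F(T_1,\ldots,T_j)$.

The proof of the triangle uses a diagram with curves $\bo\alpha,\bo\beta,\bo\gamma,\bo\delta$, in which $\bo\alpha$ and all but the last $\beta$-curve describe the exterior of $c$. Choose $\omega_i$ to represent $c_i$ in this exterior. Give every polygon with an $\alpha$-edge the additional weight \eqref{eq:weight}; in other words, put a rank one local system on $\mathbf T_\alpha$. The weights multiply under juxtaposition, so the associativity relations among the polygon maps still hold. The counts of polygons without an $\alpha$-edge, which are where the three slopes enter the argument, do not change. The last input to the triangle detection lemma is that certain maps from a set of curves to a small translate are isomorphisms. These are nearest-point maps plus terms of larger area, and they remain isomorphisms because the weights are units. This gives the triangle over $\Lambda$.

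Let $\mathcal C$ be the complex of $Y$ over the principal ideal domain $\Lambda[T^{\pm1}]$. The module $H(\mathcal C)$ has rank $r(Y;c_1,\ldots,c_j,c)$. By the universal coefficient theorem, the third term of the triangle contains $H(\mathcal C)/(T^p-1)H(\mathcal C)$, whose dimension over $\Lambda$ is at least $p$ times this rank. The inequality follows from exactness.
\end{proof}

Hedden and Mark \cite{HM18} use the case $j=0$ of this triangle in a similar way to bound fractional Dehn twist coefficients.

\subsection{Nonvanishing}\label{subsec:nonvanishing}

\begin{lem}\label{lem:taut}
If $Y$ is taut and $\F=\Q$, then $r(Y;c_1,\ldots,c_j)\ge1$.
\end{lem}

\begin{proof}
By \cite[Corollary 2.9]{Wan21}, for any twisting class and any $p\ge1$, the homology of $Y$ with coefficients in $\Q[T]/(T^p-1)$ has dimension at least $p$ over $\Q$. Suppose that $r=0$. Then the differential has a nonzero minor $f(T_1,\ldots,T_j)$ whose size is half the number of generators. Choose integers $e_i$ with $f(T^{e_1},\ldots,T^{e_j})\neq0$. The homology over $\Q[T^{\pm1}]$ twisted along $\sum e_ic_i$ is then a torsion module, of some finite dimension $e$ over $\Q$. The homology with coefficients in $\Q[T]/(T^p-1)$ therefore has dimension at most $2e$ for every $p$, a contradiction.
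\end{proof}

\subsection{Random twisting}\label{subsec:random}

\begin{proof}[Proof of Proposition~\ref{prop:growth}]
In each of the two cases we define numbers $\rho_0,\ldots,\rho_s$, where $\rho_j$ depends only on $n_{j+1},\ldots,n_s$, such that $\rho_0$ is the dimension to be bounded, $\rho_s\ge1$, and
\begin{equation}\label{eq:two}
\rho_{j-1}(n_j)+\rho_{j-1}(n_j')\ge|n_j-n_j'|\,\rho_j
\end{equation}
for any two values $n_j,n_j'$ of the $j$th coordinate, with the later coordinates fixed.

Granting this, fix $n_{j+1},\ldots,n_s$ and call $n_j$ \emph{bad} if $\rho_{j-1}(n_j)<m_j\rho_j$. By \eqref{eq:two}, two bad values differ by less than $2m_j$. So $n_j$ is bad with probability at most $2m_j/M_j$. If no coordinate is bad, then
\[
\rho_0\ge m_1\rho_1\ge\cdots\ge m_1\cdots m_s\,\rho_s\ge m_1\cdots m_s,
\]
as required.

For knot Floer homology, take $\F=\Q$. Let $Y_j$ be obtained from the exterior of $K$, with two meridional sutures, by $0$-surgery on $\partial D_i$ for $i\le j$ and $(-1/n_i)$-surgery on $\partial D_i$ for $i>j$. Let $c_i$ be the core of the $i$th surgery, and set $\rho_j=r(Y_j;c_1,\ldots,c_j)$. The linking numbers between distinct curves among $K,\partial D_1,\ldots,\partial D_s$ vanish, so $H_2(Y_j)\cong\Z^j$ has a basis dual to $c_1,\ldots,c_j$, and Remark~\ref{rem:signs} applies. The manifold $Y_0$ is the sutured exterior of $K(n)$, so $\rho_0=\dim\HFK(K(n);\Q)$ by \cite[Proposition 9.2]{Juh06}. The slopes $-1/n_j$ and $-1/n_j'$ are integer framings of $c_j\subset Y_j$ that differ by $|n_j-n_j'|$ meridians, so \eqref{eq:two} is Lemma~\ref{lem:ineq}.

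In $Y_s$, each punctured disc $D_i$ caps off to an annulus. Cutting along these annuli gives the exterior of $K(\infty,\ldots,\infty)$, in which they become meridional annuli. This exterior is irreducible and meridional annuli are incompressible, so $Y_s$ is irreducible. The meridian of $K$ has infinite order in $H_1(Y_s)$, so the annuli $R_\pm$ are incompressible. Hence $Y_s$ is taut, and $\rho_s\ge1$ by Lemma~\ref{lem:taut}.

For the double branched cover, take $\F=\F_2$. Let $Y_j$ be the double branched cover of $K(\infty,\ldots,\infty,n_{j+1},\ldots,n_s)$ with a ball removed and one suture. A ball around $D_i$ lifts to a solid torus. Let $c_i$ be its core, and set $\rho_j=r(Y_j;c_1,\ldots,c_j)$. By the Montesinos trick, $Y_{j-1}$ is an integer surgery on $c_j\subset Y_j$, and each full twist changes the framing by two meridians. So Lemma~\ref{lem:ineq} again gives \eqref{eq:two}.

The double branched cover of a nonsplit link is a connected sum of irreducible manifolds \cite[Proposition 5.1]{HN10}, so it contains no nonseparating sphere. By \cite[Theorem 1.1]{AL19}, which builds on \cite{Ni13}, the group $\HF$ with Novikov coefficients twisted by a real cohomology class vanishes only if the class is nonzero on some embedded sphere. Apply this to the class dual to $\sum e_ic_i$, where the real numbers $e_i$ are linearly independent over $\Q$. The substitution $T_i\mapsto T^{e_i}$ embeds $\F_2(T_1,\ldots,T_s)$ in the Novikov field, so $\rho_s\ge1$.
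\end{proof}

\section{Knots from circuits}

Section~\ref{subsec:prelims} collects some facts about skein-bounded invariants and nonsplit links. In section~\ref{subsec:circuits} we attach a knot to a monotone circuit, and in section~\ref{subsec:graph} we attach a circuit to a graph. The results of the introduction are proved in section~\ref{subsec:proofs}.

\subsection{Preliminaries}\label{subsec:prelims}

The invariant $\dim\HFK(L;\F_2)$ is skein-bounded with $C=4$. Indeed, the third term of the skein exact triangle \cite[Section 10]{OS04} consists of one or four copies of $\HFK(L_0)$, and a split unknot doubles the dimension.

The invariant $\dim\rKR_N(L;\F)$ is skein-bounded with $C=N$. The cube of resolutions gives two exact triangles, one relating $L_+$ and one relating $L_-$ to $L_0$ and the singular resolution; see \cite[section 3.1]{Wan21}. The underlying short exact sequences split as modules over the basepoint operator, so the triangles exist for any crossing and any basepoint. They show that the dimensions for $L_+$ and $L_-$ differ by at most twice the dimension for $L_0$. A split unknot multiplies the dimension by $N$.

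If $d$ is skein-bounded and $J$ is a knot, then $L\mapsto d(L\#J)$, with the sum taken at the basepoint, is skein-bounded with the same constant.

\begin{lem}\label{lem:skein}
Let $d$ be skein-bounded with constant $C$.
\begin{enumerate}[noitemsep]
\item For a single twisting disc and $n\ge0$, we have $d(L(n))\le d(L(0))+Cn\,d(L(\infty))$.
\item If $L$ has $\ell$ components and a diagram with $c$ crossings, then $d(L)\le(c+1)!\,C^{2c+\ell}\,d(U)$.
\end{enumerate}
\end{lem}

\begin{proof}
The links $L(n+1)$ and $L(n)$ differ by a crossing change whose oriented resolution is $L(\infty)$, which gives the first statement. For the second, induct on $c$. At most $c$ crossing changes turn $L$ into an unlink, and each oriented resolution along the way has $c-1$ crossings and at most $\ell+1$ components. Thus
\[
d(L)\le\bigl(C^{\ell}+c\cdot C\cdot c!\,C^{2c+\ell-1}\bigr)d(U)\le(c+1)!\,C^{2c+\ell}\,d(U).\qedhere
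\]
\end{proof}

Recall that the exterior of a nonsplit link with at least two components has incompressible boundary. Note also that a union of nonsplit sublinks with a common component is nonsplit.

\begin{lem}\label{lem:belt}
Let $D$ be a twisting disc for a link $L$. If the link $L(\infty)$ obtained by cutting at $D$ is nonsplit, then $L\cup\partial D$ is nonsplit.
\end{lem}

\begin{proof}
Suppose not, and choose a splitting sphere $P$ for $L\cup\partial D$ that meets $D$ in as few circles as possible. No circle encloses exactly one point of $L\cap D$, because a meridian is nonzero in $H_1(S^3\setminus L)$. No circle encloses neither point, since surgery on an innermost such circle would give a splitting sphere with fewer intersections. So every circle encloses both points.

If $P\cap D$ is empty, then $P$ splits $L(\infty)$. Otherwise, take a circle that is innermost on $P$. The disc it bounds in $P$ and the disc it bounds in $D$ form a sphere that meets $L$ only in the two points $L\cap D$. This sphere misses $L(\infty)$ and has one of the two new arcs on each side. In both cases $L(\infty)$ is split, a contradiction.
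\end{proof}

\begin{lem}\label{lem:gate}
Let $L\cup A\cup A'$ be a nonsplit link, where $A$ and $A'$ are single components. Let $\gamma$ be an arc from $A$ to $A'$, otherwise disjoint from the link, in which a local trefoil is tied. Let $H$ be a regular neighborhood of $A\cup\gamma\cup A'$, and let $X\subset H$ be a knot that represents the commutator of a basis of $\pi_1(H)$. Then $L\cup X$ is nonsplit.
\end{lem}

\begin{proof}
The exterior of $L\cup X$ is the union along $\partial H$ of $H\setminus N(X)$ and the exterior $E$ of $L\cup H$. It suffices to show that both pieces are irreducible and that $\partial H$ is incompressible in both.

The curve $X$ is null-homologous but not null-homotopic in $H$. So it lies neither in a ball nor in a solid torus obtained by compressing $H$. This settles the first piece. A sphere in $E$ bounds a ball disjoint from $L\cup A\cup A'$, and this ball also misses $\gamma$, so $E$ is irreducible.

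Let $B$ be a ball that meets $\gamma$ in the knotted arc and misses the link. The annulus $Q=\partial B\cap E$ cuts $E$ into a trefoil exterior $E_1=B\cap E$ and a second piece $E_0$. The surface $\partial H$ meets $E_1$ in a meridional annulus. It meets $E_0$ in two disjoint punctured tori, one around $A$ and one around $A'$.

We claim that the punctured tori and $Q$ are incompressible in $E_0$. A nonseparating curve on a punctured torus is essential on $\partial N(A)$ or $\partial N(A')$, so it bounds no disc in the exterior of the nonsplit link. Any other essential curve on these three surfaces is a meridian of $\gamma$. A disc bounded by it would give a sphere that meets $\gamma$ once and misses the link, and such a sphere separates $A$ from $A'$. This proves the claim. The two meridional annuli in $\partial E_1$ are incompressible in $E_1$.

Now let $\Delta\subset E$ be a compressing disc for $\partial H$ that meets $Q$ minimally. The usual disc exchanges remove circles of intersection and arcs that are inessential in $Q$, so $\Delta\cap Q$ consists of spanning arcs. It is nonempty by the previous paragraph. An outermost arc on $\Delta$ cuts off a disc whose boundary consists of a spanning arc of $Q$ and an arc in $\partial H$. This disc cannot lie in $E_0$, where the two boundary circles of $Q$ belong to different punctured tori. It cannot lie in $E_1$, whose boundary is incompressible. So $\partial H$ is incompressible in $E$.
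\end{proof}

\subsection{Circuits}\label{subsec:circuits}

\begin{df}
A \emph{circuit} is a finite sequence of nodes. The first node is the \emph{input}. Every other node is either an \emph{OR node} with one or two parents or an \emph{AND node} with two distinct parents, and parents precede their children.

Given a set $S$ of nodes, we define held and live nodes recursively. The input is \emph{held}. An OR node is held if it has a live parent, and an AND node is held if both of its parents are live. A node is \emph{live} if it is held and not in $S$.

The set $S$ is \emph{feasible} if all of its nodes are held. It is \emph{tight} if, in addition, every live node has a held child and every held OR node has exactly one live parent.
\end{df}

A \emph{realization} of a circuit consists of a knot $O$ with a basepoint and, for each node $x$, a ball $B_x$, a closed curve $X_x\subset B_x$ called the \emph{tip}, and a band $f_x$ from $O$ to $X_x$. The balls are pairwise disjoint, and so are the bands. Each band $f_x$ passes once through the ball of each child of $x$ before it ends in $B_x$. The contents of $B_x$ are given by one of the following fixed models.
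\begin{itemize}
\item If $x$ is the input, then $B_x$ contains an arc of $O$, and $X_x$ bounds a disc that meets this arc once.
\item If $x$ is an OR node, then the bands of its parents pass straight through $B_x$, and $X_x$ bounds a disc that meets each of them in a cocore.
\item If $x$ is an AND node, then the bands of its parents pass straight through $B_x$. Take disjoint small discs $D$ and $D'$, each meeting one of these bands in a cocore. Join $\partial D$ to $\partial D'$ by an arc $\gamma$ that otherwise misses the discs and bands and has a local trefoil. Stretch $D$ along $\gamma$ by a narrow tongue until it touches $D'$ at one point, where the two boundary curves are perpendicular. Thicken each boundary curve to a narrow annulus perpendicular to its disc, so that the two annuli are plumbed at this point. Their union is a punctured torus $\Theta$, and $X_x=\partial\Theta$.
\end{itemize}
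In each model, $B_x$ also contains the end of $f_x$, which meets the surfaces named above only where it is attached to $X_x$. It contains nothing else.

The AND model has two properties. First, if either parent band is removed, then $\Theta$ can be compressed along $D$ or $D'$, so $X_x$ bounds a disc that misses the other band. Second, $X_x$ is obtained from the original curves $\partial D$ and $\partial D'$ as in Lemma~\ref{lem:gate}.

Let $K$ be the result of surgery along all of the bands. The bands join $O$ and the tips in the pattern of a tree, so $K$ is a knot and the two sides of each band are oppositely oriented. For each node $x$, take a twisting disc that meets $f_x$ in a cocore near $O$. If there are $k$ nodes, this defines $K(n)$ for $n\in(\Z\cup\{\infty\})^k$. We write $S(n)=\{x:n_x=\infty\}$.

\begin{lem}\label{lem:retract}
Suppose that $S(n)$ is feasible. Then $K(n)$ is isotopic to the link formed by $O$ and the tips of the held nodes, after surgery along the twisted bands of the live nodes. In particular, $K(n)$ does not depend on the number of twists at a node that is not held.
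\end{lem}

\begin{proof}
The two halves of a cut band retract, so the bands of $S(n)$ may be deleted. Now take the nodes that are not held, in order. When we reach such a node $x$, the bands of all earlier nodes that are not live have been deleted. These include every parent band if $x$ is an OR node, and at least one if $x$ is an AND node. So $X_x$ bounds a disc in $B_x$ whose interior misses the current link and the band $f_x$. The union of this disc and the twisted band guides an isotopy that deletes both $X_x$ and $f_x$.
\end{proof}

\begin{lem}\label{lem:tight}
If $S(n)$ is tight, then $K(n)$ is nonsplit.
\end{lem}

\begin{proof}
For each live node $y$ and each held child $x$ of $y$, choose a curve $A_{yx}\subset B_x$ that bounds a small disc meeting $f_y$ in a cocore. If $x$ is an AND node, use the original curve $\partial D$ or $\partial D'$. If $x$ is an OR node, use a subdisc of the disc bounded by $X_x$.

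Let $L_i$ be the link described in Lemma~\ref{lem:retract}, built from the first $i$ nodes only. Let $L_i^+$ be its union with the curves $A_{yx}$ for which $y$ is among the first $i$ nodes and $x$ is not. We show by induction that $L_i^+$ is nonsplit. This holds for $L_0^+=O$, and $L_k^+$ is isotopic to $K(n)$.

Let $x$ be node $i+1$. If $x$ is not held, then $L_{i+1}^+=L_i^+$. Suppose that $x$ is held, and let $L'$ be obtained from $L_i^+$ by removing the curves $A_{yx}$ and adding $X_x$. We claim that $L'$ is nonsplit. If $x$ is the input, then $L'$ is $O$ together with a meridian. If $x$ is an OR node, then it has exactly one live parent $y$, and the band of any other parent is absent. So $X_x$ is isotopic to $A_{yx}$ in the complement of the rest of the link. If $x$ is an AND node, the claim is Lemma~\ref{lem:gate}.

If $x\in S(n)$, then $L_{i+1}^+=L'$. If $x$ is live, let $L''$ be the result of surgery on $L'$ along the twisted band $f_x$. By Lemma~\ref{lem:belt}, the link $L''\cup A_{xz}$ is nonsplit for each held child $z$ of $x$. There is at least one such child, and $L_{i+1}^+$ is the union of these links, so it is nonsplit.
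\end{proof}

\begin{lem}\label{lem:upper}
Suppose that $K$ has a diagram with $c$ crossings in which each twisting disc spans two adjacent strands. If $d$ is skein-bounded with constant $C$ and the $n_x$ are positive integers, then
\[
d(K(n))\le(2C)^k\,(c+1)!\,C^{2c+k+1}\,d(U)\max_{S\text{ feasible}}\ \prod_{x\in S}n_x.
\]
\end{lem}

\begin{proof}
We expand one node at a time, in order. At each stage, $d(K(n))$ is bounded by a sum indexed by the feasible sets $S$ of nodes already treated. The term for $S$ is $\prod_{x\in S}(Cn_x)$ times the value of $d$ on the link that is cut at $S$, untwisted at the other treated nodes, and twisted as before at the remaining nodes.

Let $x$ be the next node. If $x$ is not held with respect to $S$, we replace $n_x$ by $0$, which does not change the link by Lemma~\ref{lem:retract}. If $x$ is held, we apply the first part of Lemma~\ref{lem:skein}, and obtain the terms for the feasible sets $S$ and $S\cup\{x\}$.

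At the end there are at most $2^k$ terms. Each involves a link with at most $c$ crossings and $k+1$ components, to which we apply the second part of Lemma~\ref{lem:skein}.
\end{proof}

\subsection{The circuit of a graph}\label{subsec:graph}

\begin{proof}[Proof of Proposition~\ref{prop:construction}]
Set $W=v^4$. The circuit consists of an input $z_0$ followed by $v$ layers. Layer $i$ is built from the node $z_{i-1}$ as follows.
\begin{itemize}
\item For each vertex $u$, there are $W$ \emph{heavy} OR nodes $y_1,\ldots,y_W$, each with the single parent $z_{i-1}$. They are combined by a chain of AND nodes $p_j=\mathrm{AND}(p_{j-1},y_j)$ for $2\le j\le W$, where $p_1=y_1$. Write $w_u=p_W$.
\item For each edge $e=uu'$, there are OR nodes $s_{e,u}$ and $s_{e,u'}$ with single parents $w_u$ and $w_{u'}$, and an OR node $o_e$ with parents $s_{e,u}$ and $s_{e,u'}$.
\item The nodes $o_e$ are combined by a chain of AND nodes, and $z_i$ is the end of this chain. If there is only one edge, then $z_i=o_e$.
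\end{itemize}
There are $O(v^6)$ nodes. The heavy discs are those of the heavy nodes.

We draw a realization with $O(v^6)$ crossings. For each of the $v^2$ pairs of a layer $i$ and a vertex $u$, place the balls of the nodes $y_j$ and $p_j$ in a row inside a rectangle. Draw an arc of $O$, a segment of the band of $z_{i-1}$, and the bands of these nodes in a pattern that is periodic in $j$, except at the two ends. Only $O$ and the bands of $z_{i-1}$ and $w_u$ leave the rectangle. So it has $O(W)$ crossings and a bounded number of endpoints. Give each of the other $O(v^3)$ nodes its own rectangle of bounded complexity, containing its ball, an arc of $O$, and the foot of its band.

Line up the rectangles with all endpoints on their top sides. Join the endpoints by semicircular arcs and bands, so that $O$ closes up and each band visits the balls of its children before reaching its own tip. This takes $O(v^3)$ semicircles, which create $O(v^6)$ crossings. Choose these crossings arbitrarily. The whole diagram is produced in polynomial time.

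To prove the first statement, let $I$ be an independent set of size $\alpha(G)$. In every layer, put into $S$ the heavy nodes of the vertices of $I$, and one of the nodes $s_{e,u},s_{e,u'}$ for each edge $e=uu'$ with neither endpoint in $I$. If $z_{i-1}$ is live, then all heavy nodes of layer $i$ are held, and $w_u$ is live exactly when $u\notin I$. So each $o_e$ has exactly one live parent, and $z_i$ is live. By induction, $S$ is feasible and every held OR node has exactly one live parent. Now add to $S$ every live node that has no held child. This does not change which nodes are held, so the resulting set is tight. It contains at least $vW\alpha(G)=v^5\alpha(G)$ heavy nodes, and Lemma~\ref{lem:tight} applies.

To prove the second statement, let $S$ be any feasible set, and let $I_i$ be the set of vertices that have a heavy node of layer $i$ in $S$. If $u\in I_i$, then the node $w_u$ of layer $i$ is not live. So if $I_i$ contains both ends of an edge, then $z_i$ is not live. In that case no node of a later layer is held, and $I_j$ is empty for all $j>i$. Hence at most one of the sets $I_i$ fails to be independent, and the number of heavy nodes in $S$ is at most
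\[
W\bigl(v\,\alpha(G)+v\bigr)\le2v^5\alpha(G).
\]
Since $c$ and $k$ are at most $av^6$ and $v\ge2$, the factor $(2C)^k(c+1)!\,C^{2c+k+1}$ in Lemma~\ref{lem:upper} is at most $v^{bv^6}$ for a constant $b$ that depends only on $C$.
\end{proof}

\subsection{Proofs of the main results}\label{subsec:proofs}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We first bound $h$ on both sides. In cases (a) and (b), let $g(K)=\dim\HFK(K;\Q)$. For every knot $K$ and every field $\F$,
\[
\dim\HFK(K;\Q)\le\dim\rKh(K;\Q)\le\dim\rKR_N(K;\Q)\le\dim\rKR_N(K;\F)
\]
by \cite{Dow24}, by \cite[Theorem 5]{Wed19}, and by the universal coefficient theorem. The last of these also gives $g(K)\le\dim\HFK(K;\F_2)$. Let $d$ be $\dim\HFK(\,\cdot\,;\F_2)$ in case (a), and $\dim\rKR_N(\,\cdot\,;\F)$ in case (b). In case (c), let $g=h$ and let $d$ be $\dim\rKR_2(\,\cdot\,;\F_2)$, so that $h\le d$ by \cite{OS05}. In all cases
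\[
g\le h\le d
\]
on knots, the invariant $d$ is skein-bounded with $d(U)=1$, and $g$ is multiplicative under connected sum by the K\"unneth formula.

We use the PCP theorem \cite{ALM98} in the following form. For every $\kappa>1$, there are a rational $\eta>0$ and a polynomial-time map from formulas to graphs $G$ with at least one edge such that
\[
\alpha(G)\ge\eta v\ \text{ if the formula is satisfiable},\qquad \alpha(G)\le\eta v/\kappa\ \text{ otherwise}.
\]
For some $\kappa>1$, this is the standard reduction to the independent set problem \cite[Chapter 11]{AB09}. The general case follows by taking lexicographic powers of $G$, which raise $v$ and $\alpha(G)$ to the same power. We may assume that $R$ is an integer, and we take $\kappa=6R$.

Apply Proposition~\ref{prop:construction} to $G$. Let $A$ be a positive integer, to be chosen below. Set $m_i=v^A$ if the $i$th disc is heavy and $m_i=1$ otherwise. Choose the $n_i$ independently and uniformly from $\{1,\ldots,20km_i\}$, and let $J=K(n)$. This knot has a diagram whose number of crossings $c_1$ is polynomial in $v$.

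Let $S$ be the set in the first part of Proposition~\ref{prop:construction}. Condition on the $n_i$ with $i\notin S$, and apply Proposition~\ref{prop:growth} to the discs in $S$. With probability at least $9/10$,
\begin{equation}\label{eq:lower}
g(J)\ge v^{Av^5\alpha(G)}.
\end{equation}
Next, apply the second part of Proposition~\ref{prop:construction} to the invariant $L\mapsto d(L\#J')$, where $J'$ is any knot. For every outcome of the random choices,
\begin{equation}\label{eq:upper}
d(J\#J')\le v^{bv^6}(20k)^k\,v^{2Av^5\alpha(G)}\,d(J')\le v^{b'v^6+2Av^5\alpha(G)}\,d(J'),
\end{equation}
where $b'\ge1$ is a constant that does not depend on $A$.

Now fix $A$ with $b'\le A\eta/\kappa$. Let $\tau=3A\eta v^6\log_2(v)/\kappa$, which is at least $3$, and choose an integer $t_0$ with $\tau\le t_0\le2\tau$. Let $q$ be an integer, polynomial in $c_1$, with $q\ge c_1^{1/\epsilon}$. The algorithm outputs the connected sum $\#^qJ$ and the integer $t=qt_0$. The diagram has $c=qc_1$ crossings, and
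\[
c^{1-\epsilon}\le q^{1-\epsilon}c_1\le q\le t.
\]
If the formula is unsatisfiable, then $q$ applications of \eqref{eq:upper} give
\[
\log_2h(\#^qJ)\le q\,(b'+2A\eta/\kappa)\,v^6\log_2v\le q\tau\le t.
\]
If it is satisfiable and \eqref{eq:lower} holds, then
\[
\log_2h(\#^qJ)\ge q\log_2g(J)\ge qA\eta v^6\log_2v=2Rq\tau\ge Rt.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
An estimate of $\log h$ to within a factor $\beta$ distinguishes the two cases of Theorem~\ref{thm:main} when $R>\beta^2$. An estimate of $h$ to within a factor $2^{c^{1-\epsilon}}\le2^t$ distinguishes them when $R=4$. A randomized algorithm for either task therefore gives $\NP\subseteq\mathsf{BPP}$, which implies $\NP=\mathsf{RP}$ \cite{Ko82}. A quantum algorithm gives $\NP\subseteq\mathsf{BQP}$.

From a diagram with $c$ crossings, one can build in polynomial time a triangulation of $S^3$ with $O(c)$ tetrahedra that contains the knot in its $1$-skeleton \cite{HLP99}. It lifts to a triangulation of the rational homology sphere $\Sigma(K)$ with $O(c)$ tetrahedra. The statement about $3$-manifolds now follows from case (c), applied with $\epsilon/2$ in place of $\epsilon$.
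\end{proof}

\end{document}
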